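\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Dt}{\widetilde{D}}
\newcommand{\Zt}{\widetilde{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ls}{\lesssim}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\step}[1]{\smallskip\noindent\underline{#1}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\diag}{diag}

\title{Kink resolution and the sharp threshold for complete coarsening\\
for the Cahn--Hilliard equation on the line}
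\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the long-time behavior of the Cahn--Hilliard equation on the line for all initial data of finite energy. Every solution resolves into finitely many kinks that drift apart. Coarsening need not go to completion: for data connecting the two phases, any odd number $N$ of kinks can survive forever. What limits $N$ is the tail of the data. For disturbances that are integrable up to a term of order $1/|x|$, we show that $N\ge3$ kinks survive only if the excess mass in each of $(-R,0)$ and $(0,R)$ grows at least like $2(N-1)G''(1)^{-1/2}\log R$, where $G$ is the potential. This constant is optimal for every $N$. The proofs combine a Nash-type inequality, duality, a monotone functional for the layer dynamics, and a topological argument.
\end{abstract}

\section{Introduction}

This paper is about the final state of solutions of the Cahn--Hilliard equation
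\begin{equation}\label{ch}
u_t=\mu_{xx},\quad \mu:=G'(u)-u_{xx}\qquad(t>0,\ x\in\R),\qquad u(0,\cdot)=u_0 .
\end{equation}
The potential $G$ is even with wells at $\pm1$ (see Assumption~\ref{a:G}), and we put
\[
\lambda:=\sqrt{G''(1)}.
\]
For $G(u)=\frac14(1-u^2)^2$ this is $\sqrt2$. Along the flow, the energy and the dissipation
\[
E:=\int\tfrac12u_x^2+G(u)\dd x,\qquad D:=\int\mu_x^2\dd x
\]
satisfy $\dot E=-D$. Let $v$ be the kink, that is, the odd increasing solution of $v''=G'(v)$ with limits $\pm1$, and let $e_*:=E(v)$. A function with the same limits as $v$ has finite energy exactly when it lies in $v+H^1$.

Otto, Scholtes, and Westdickenberg \cite{OSW} proved that $u$ relaxes to a kink, with $E-e_*=O(t^{-1/2})$, under the two hypotheses
\begin{equation}\label{osw}
u_0-v\in L^1\qquad\text{and}\qquad E(u_0)<3e_* .
\end{equation}
The second hypothesis excludes states with three well-separated layers. Their motivation was coarsening, in which layers attract each other and annihilate in pairs. On the line, the only stationary states of finite energy are $\pm1$ and the translates of $\pm v$. One might therefore expect that \eqref{osw} is technical and that every solution in $v+H^1$ ends with a single layer. We drop both hypotheses, show that this expectation is wrong, and find the threshold at which it fails.

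For odd $N$ and $c_1<\dots<c_N$, define the $N$-kink
\[
w_c:=\sum_{i=1}^Ns_i\,v(\cdot-c_i),\qquad s_i:=(-1)^{i+1}.
\]
The first result holds in the whole energy space.

\begin{theorem}[Resolution]\label{t:res}
Let $u_0\in v+H^1$. There is an odd number $N=N(u_0)$ such that $u(t)$ has exactly $N$ zeros $c_1(t)<\dots<c_N(t)$ for all large $t$, and as $t\to\infty$,
\[
\norm{u(t)-w_{c(t)}}_{H^1}\to0,\qquad E(u(t))\downarrow Ne_*,\qquad c_{i+1}-c_i\to\infty,\qquad c_i=o(t^{1/2}).
\]
If in addition $u_0-v\in L^p$ with $1\le p<2$, then $E(u(t))-Ne_*=O(t^{\frac12-\frac1p})$.
\end{theorem}

The same resolution, with $N$ even, holds for the remaining finite-energy data $u_0\in\pm1+H^1$; see Remark~\ref{r:even}. The main question is which $N$ occur. The critical disturbances turn out to be those whose mass diverges logarithmically. Let
\[
\X:=\bigl\{g_1+g_2+g_3'\ :\ g_1\in L^1,\ (1+|x|)g_2\in L^\infty,\ g_3\in L^2\cap L^\infty\bigr\}.
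\]
We measure the excess mass on the two half-lines by
\[
M_+(R):=\int_0^R(1-u_0)\dd x,\qquad M_-(R):=\int_{-R}^0(1+u_0)\dd x,\qquad
\alpha_\pm:=\liminf_{R\to\infty}\frac{M_\pm(R)}{\log R}.
\]

\begin{theorem}[Number of surviving kinks]\label{t:count}
Let $u_0-v\in H^1\cap\X$ and $N=N(u_0)$. Then
\[
E(u(t))-Ne_*=O(t^{-1/2}),\qquad c_i=O(\log t),\qquad
\sum_{i=1}^Ns_ic_i=-\frac12\int_{-\sqrt t}^{\sqrt t}u_0\dd x+O(1).
\]
If $N\ge3$, then
\begin{equation}\label{count}
\min\{\alpha_-,\alpha_+\}\ \ge\ \frac{2(N-1)}{\lambda}.
\end{equation}
In particular, if $\min\{\alpha_-,\alpha_+\}<4/\lambda$, the solution relaxes to a single kink, whatever its energy.
\end{theorem}

The constant in \eqref{count} cannot be improved for any $N$.

\begin{theorem}[Persistence]\label{t:exist}
Let $N\ge3$ be odd, $\alpha>2(N-1)/\lambda$, and $\epsilon>0$.
\begin{itemize}
\item[(i)] There is a smooth $u_0\in v+H^1$ with
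\begin{equation}\label{data}
u_0(x)=v(x)-\frac\alpha x+O(e^{-\lambda|x|})\ \text{ as }|x|\to\infty,\qquad E(u_0)\le Ne_*+\epsilon,
\end{equation}
whose solution has exactly $N$ zeros for all $t\ge0$. They satisfy
\[
c_i(t)=\Bigl(i-\frac{N+1}2\Bigr)\frac{\log t}\lambda+O\bigl((\log t)^{3/4}\bigr).
\]
\item[(ii)] If $N=3$, there is also a smooth $u_0$ satisfying \eqref{data} with the following property. For every sufficiently small $p\in L^1\cap H^3$, the solution starting from $u_0+p$ has exactly three zeros for all $t\ge0$, and
$c_i(t)=(i-2)\frac\alpha4\log t+O((\log t)^{3/4})$.
\end{itemize}
\end{theorem}

For the quartic potential and data with the tail in \eqref{data}, coarsening is therefore always complete if $\alpha<2\sqrt2$. If $\alpha>2\sqrt2$, it is incomplete for a set of data that is open under integrable perturbations.

\begin{corollary}
The set of $u_0$ with $N(u_0)=1$ is open and dense in $v+H^1$. It contains every $u_0$ that satisfies one of the two conditions in \eqref{osw}. For each $\epsilon>0$, its complement contains data with $E(u_0)\le3e_*+\epsilon$ and $u_0-v\in L^p$ for all $p>1$.
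\end{corollary}

Indeed, by Theorem~\ref{t:res}, $N=1$ if and only if $E(u(t))<3e_*$ for some $t$, and this is an open condition. The set contains $v+(H^1\cap L^1)$ by Theorem~\ref{t:count}, so it is dense. The last claim is Theorem~\ref{t:exist}.

\begin{remark}[What is not proved]
The constants in Theorems~\ref{t:res} and~\ref{t:count} depend on $u_0$ in a way that we do not quantify, whereas the estimates of \cite{OSW} are explicit in $\norm{u_0-v}_1$. We prove \eqref{count} only in the class $\X$ and only for odd $N$. We do not decide whether equality can occur in it.
\end{remark}

\subsection{Remarks on the method}

At late times $u$ is close to $s_j$ on the plateau $(c_j,c_{j+1})$, where $c_0=-\infty$, $c_{N+1}=\infty$ and $s_0=-1$. Let $U$ be a primitive of $u$ with $U_t=\mu_x$. Near the kinks, $U$ is close to $s_j(x-2Z_j(t))$ on the $j$-th plateau, and $Z_j$ records the mass that has crossed this plateau. The positions and the gaps are
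\begin{equation}\label{cZ}
c_i=Z_{i-1}+Z_i,\qquad \ell_j:=c_{j+1}-c_j=Z_{j+1}-Z_{j-1}.
\end{equation}
With $\kappa>0$ defined by $1-v(x)=\kappa e^{-\lambda x}+O(e^{-2\lambda x})$ as $x\to\infty$, we set
\begin{equation}\label{aJ}
a_j:=2\kappa^2\lambda^2e^{-\lambda\ell_j},\qquad J_j:=\frac{a_{j+1}-a_{j-1}}{4\ell_j}\qquad(1\le j\le N-1),\qquad a_0:=a_N:=0 .
\end{equation}
The core of the paper is to justify, for all large times and up to an error $O(\sqrt{\log t})$ in $Z$, the reduced system
\begin{equation}\label{reduced}
\dot Z_j=J_j\quad(1\le j\le N-1),\qquad 2Z_N=M_+(\sqrt t),\qquad 2Z_0=-M_-(\sqrt t).
\end{equation}

The threshold can be read off from \eqref{reduced}. A gap survives only if $a_j$ is roughly at most $1/t$, that is, if $\ell_j$ is at least about $\lambda^{-1}\log t$. Since $J_1\ge0\ge J_{N-1}$, the $(N-1)/2$ bounded plateaus of a given phase can gain mass only from one of the two tails. Comparing supply and demand gives \eqref{count}. Conversely, a larger supply can be passed along the chain so that all gaps grow like $\lambda^{-1}\log t$. This motion is unstable in every direction, and we find it by shooting.

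The difficulty is one of size. The fluxes in \eqref{reduced} are of order $1/t$, while the energy controls fluxes only to order $t^{-3/4}$, and each flux affects its neighbors at relative order $1/\log t$. We deal with this in two steps. A duality argument shows that $Z_0$ and $Z_N$ are close in $L^2(\mathrm dt)$ to functions of small total variation, and the remainder is removed by an integration by parts in time. The total variation of the inner $Z_j$ is controlled by a sum of the differences $|\ell_i-\ell_j|$. This sum increases because mass moves from shorter plateaus to longer ones.

\subsection{Previous results and optimality}

Stability of the kink under small localized perturbations was proved by Bricmont, Kupiainen, and Taskinen \cite{BKT}, by Carlen, Carvalho, and Orlandi \cite{CCO}, and by Howard \cite{H}. Kwon and Shim \cite{KS} recently gave a perturbative $L^2$ argument that avoids such localization. Perturbations of order one, with energy below $3e_*$, are treated in \cite{OW} for $\dot H^{-1}$ data and in \cite{OSW} for $L^1$ data. The latter is the starting point of the present paper. Biesenbach, Schubert, and Westdickenberg \cite{BSW} extend its method to two layers, on the torus and during the metastable stage on the line. On bounded domains, the slow motion of several layers is studied in \cite{ABF,BX,SW}. We know of no earlier solution of \eqref{ch} with finite energy that keeps several layers for all time.

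Several ingredients are borrowed. The pairing of a Nash-type inequality with duality comes from \cite{OSW}, and our version of the inequality uses Schonbek's Fourier splitting \cite{S}. The interaction $a_j$ is that of Carr and Pego \cite{CP}, and the inner equations in \eqref{reduced} are those of Bates and Xun \cite{BX}. The monotonicity of $\sum|\ell_i-\ell_j|$ is the classical transfer principle for the Gini mean difference. The shooting argument is Wa\.zewski's \cite{W}, in the form used for multi-solitons in \cite{CMM}. Logarithmically spaced solitons, sustained by mutual repulsion, occur for the damped Klein--Gordon equation \cite{CMY}. Stationary clusters of attracting layers, held apart by a spatial inhomogeneity, appear in \cite{ACH}. In Theorem~\ref{t:exist} the equation is homogeneous, and the flux coming from the tails takes over that role.

The energy decay rates above are those of the squared $L^2$ norm for the heat equation. The optimality of \eqref{count} is Theorem~\ref{t:exist}.

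\subsection{Conventions and organization}

\begin{assumption}\label{a:G}
The potential $G$ is smooth and even, $G(\pm1)=0$, $G>0$ elsewhere, $G''(1)>0$, and $G'\ge0$ on $[1,\infty)$.
\end{assumption}

Since $|(\int_0^u\sqrt{2G})_x|\le\frac12u_x^2+G(u)$, the energy bounds $\norm u_\infty$. Together with the contraction principle for the semigroup $e^{-t\partial_x^4}$, this gives the following standard facts. For $u_0\in v+H^k$, $k\ge1$, there is a unique global solution with $u-v\in C([0,\infty);H^k)$. It is smooth for $t>0$, with $u-v$ in every Sobolev space, and it depends continuously on $u_0$ in $H^k$, locally uniformly in time.

\begin{notation}
We fix a bound $E_0$ for the energy. We write $X\ls Y$ or $X=O(Y)$ if $|X|\le CY$ with $C$ depending only on $G$ and $E_0$. In Section~\ref{S:count} the constant may also depend on the number $K$ in Assumption~\ref{a:K}, and in Section~\ref{S:exist} on $N$ and $\alpha$. In the statements and the proofs of Theorems~\ref{t:res} and~\ref{t:count}, and in the asymptotics of Theorem~\ref{t:exist}, it may depend on the solution. Vectors in $\R^{N+1}$ carry the maximum norm.
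\end{notation}

We prove estimates on the right half-line only. Those on the left follow from the symmetry $u(x)\mapsto-u(-x)$, which maps $Z_j$ to $-Z_{N-j}$. Theorems~\ref{t:res}, \ref{t:count}, and~\ref{t:exist} are proved in Sections~\ref{S:res}, \ref{S:count}, and~\ref{S:exist}, respectively.

\section{Relaxation under bounded initial energy}\label{S:res}

We state the ingredients, deduce Theorem~\ref{t:res}, and then prove the ingredients.

\subsection{Nonlinear ingredients and proof of Theorem \ref{t:res}}

From $\mu_t=G''(u)\mu_{xx}-\mu_{xxxx}$ we get $\dot D=-2\int G''(u)\mu_{xx}^2+\mu_{xxx}^2\dd x$. By interpolation,
\begin{equation}\label{Ddot}
\dot D+\Dt\le CD,\qquad\text{where }\ \Dt:=\norm{\mu_x}_{H^2}^2 .
\end{equation}

\begin{lemma}[Small dissipation]\label{l:cpt}
For each $\epsilon>0$ there is $\delta>0$ with the following property. If $u\in v+H^3$, $E\le E_0$, and $D\le\delta$, then $u$ has an odd number $N\le2E_0/e_*$ of zeros $c_1<\dots<c_N$, and
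$\ell_j\ge1/\epsilon$, $\norm{u-w_c}_{W^{1,\infty}}\le\epsilon$.
\end{lemma}

For such $u$ we use \eqref{aJ} and write
\[
v_i:=v(\cdot-c_i),\qquad w:=w_c,\qquad f:=u-w,\qquad a:=\textstyle\sum_ja_j,\qquad \E:=E-Ne_* .
\]

\begin{lemma}[Algebraic relationships]\label{l:static}
If $\delta$ is small enough, $D\le\delta$, and $b\ge1+\max_i|c_i|$, then
\begin{gather}
C^{-1}\norm f_{H^1}^2-Ca\le\E\le C\bigl(\norm\mu_2^2+a\bigr),\label{EE}\\
a\ls(bD)^{1/2},\qquad|\mu(x)|\ls\bigl((b+|x|)D\bigr)^{1/2},\label{aD}\\
\int\mu\,v_i'\dd x=s_i(a_i-a_{i-1})+O\bigl((bD)^{3/4}\bigr).\label{force}
\end{gather}
\end{lemma}

We fix such a $\delta$, so small that also $|u_x(c_i)|\ge v'(0)/2$. Consider a solution with $D\le\delta$ on an interval $[t_0,t_1]$, where $t_0\ge2$. Then $N$ is constant, and $|\dot c_i|\ls\norm{u_t}_\infty\ls\Dt^{1/2}$.

We now define $Z$ precisely. Fix $U$ with $U_x=u$ and $U_t=\mu_x$. Let $W$ be the primitive of $v$ with $W(x)=|x|+O(e^{-\lambda|x|})$. For $Z\in\R^{N+1}$ and $c_i=Z_{i-1}+Z_i$, put
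\[
U_Z:=\sum_{i=1}^Ns_iW(\cdot-c_i)+Z_0-Z_N .
\]
The positions $c$ determine $Z$ up to a multiple of $((-1)^j)_j$. As $N$ is odd, there is exactly one choice $Z(t)$ with $U_{Z(t)}(0)=U(t,0)$. Differentiating this relation and setting $F:=U-U_Z=\int_0^xf$, we have
\begin{equation}\label{Zdot}
|\dot Z|\ls\Dt^{1/2},\qquad|F(t,x)|\le|x|^{1/2}\norm f_2 .
\end{equation}
The kinks stay well inside $(-B,B)$, where
\[
B(t):=2\max_{t_0\le s\le t}|Z(s)|+1+\lambda^{-1}\log t .
\]
More precisely, for $t_0\le s\le t$ and $B=B(t)$,
\begin{equation}\label{outer}
\norm{w(s)-1}_{H^1(B,\infty)}+\bigl|U_{Z(s)}(B)-B+2Z_N(s)\bigr|\ls1/t .
\end{equation}

\begin{lemma}[Nash-type inequality]\label{l:nash}
There is $\theta\in(0,1)$ such that, if $T\in[t_0,t_1]$ and $B(T)^2\le\theta T$, then
\begin{equation}\label{nash}
\E(T)\le TD(T)+C\Bigl(\Xi(T)^2+T^{-1/2}+\frac{B(T)}{T^{3/2}}\Bigl(\int_{t_0}^TD^{1/2}\dd t\Bigr)^2\Bigr).
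\end{equation}
Here $\Xi(T)$ is the $L^2$ norm, at time $\theta T+\lambda^2(T-t_0)$, of the solution of the heat equation on $\{|x|>B(T)\}$ with Dirichlet conditions and initial data $u(t_0)-\sign x$. If these data equal $g_1+g_2+g_3'$, then for $1\le p\le2$,
\begin{equation}\label{Xi}
\Xi(T)\ls T^{\frac14-\frac1{2p}}\norm{g_1}_p+T^{-1/4}\norm{xg_2}_\infty+T^{-1/2}\norm{g_3}_2 .
\end{equation}
\end{lemma}

\begin{corollary}\label{c:decay}
There is $\theta_1\in(0,\theta]$ with the following property. Let $0<\gamma\le\frac12$ and $K\ge1$. Suppose that $\max\{\E,D\}(t_0)\le Kt_0^{-\gamma}$ and that, on $[t_0,t_1]$,
\[
B^2\le\theta_1t,\qquad\E\ge-t^{-1/2},\qquad\Xi^2\le Kt^{-\gamma}.
\]
Then $\max\{\E,\,D,\,\int_t^{t_1}\Dt\}\le CKt^{-\gamma}$ on $[t_0,t_1]$.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{t:res}]
Since $\int_0^\infty D\dd t<\infty$, \eqref{Ddot} gives $D\to0$ and $\int_1^\infty\Dt\dd t<\infty$. By Lemma~\ref{l:cpt}, $N$ is eventually constant, $\ell_j\to\infty$, and $a\to0$. Normalize $U$ by
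\begin{equation}\label{Unorm}
U(t,x)=\int_0^xu_0\dd y+\int_0^t\mu_x(s,x)\dd s .
\end{equation}
By \eqref{Zdot}, $Z=o(t^{1/2})$. Fix $t_0$ so large that $D\le\delta$ and $B^2\le\theta_1t$ for all $t\ge t_0$.

Both $B(T)$ and $\int_{t_0}^TD^{1/2}$ are $o(T^{1/2})$, so the last term in \eqref{nash} tends to zero. So does $\Xi$, by \eqref{Xi} and the density of $L^1\cap L^2$ in $L^2$. Moreover $\liminf TD(T)=0$. Since $\E$ is monotone, $\lim\E\le0$. Now \eqref{EE} gives $\E\downarrow0$ and $\norm f_{H^1}\to0$.

Finally,
\begin{equation}\label{shift}
u(t_0)=u_0+g',\qquad g:=\int_0^{t_0}\mu_x\dd s\in H^2 .
\end{equation}
If $u_0-v\in L^p$, then \eqref{Xi} gives $\Xi^2\ls t^{\frac12-\frac1p}$, and Corollary~\ref{c:decay} yields the rate.
\end{proof}

\subsection{Proofs of auxiliary results}

\begin{proof}[Proof of Lemma \ref{l:cpt}]
Let $E(u_n)\le E_0$ and $D(u_n)\to0$, and let $x_n\in\R$ be arbitrary. The oscillation of $\mu_n$ on unit intervals tends to zero, and testing the definition of $\mu_n$ with bump functions shows that $\mu_n$ is uniformly bounded. Hence a subsequence of $u_n(\cdot+x_n)$ converges in $C^2_{\rm loc}$ to a solution of $u''=G'(u)-\bar\mu$ with finite energy and constant $\bar\mu$. Both $G(u)$ and $u'$ vanish at infinity. So $\bar\mu=0$ and $u'^2=2G(u)$, which means that $u$ is $\pm1$ or a translate of $\pm v$.

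Take for $x_n$ a zero of $u_n$. This shows that, for large $n$, all zeros are simple and far apart, and that each carries an energy of at least $e_*/2$. Their number is odd because of the limits at infinity. For general $x_n$, the limit is a kink if the distance from $x_n$ to the zeros stays bounded, and a constant if this distance diverges. In both cases it coincides with the limit of the translated $N$-kinks.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:static}]
Let $\epsilon$ be as in Lemma~\ref{l:cpt}; it will be chosen small.

\step{Step 1: The residual.} Put $r:=G'(w)-w_{xx}$. For fixed $i$ we have
\[
w=s_iv_i+\sum_{k\ne i}y_k,\qquad y_k:=s_k\bigl(v_k-\sign(i-k)\bigr).
\]
Let $I_i$ be the set of points for which $c_i$ is a nearest zero. There $|y_k|\ls e^{-\lambda|x-c_k|}$, and Taylor expansion gives
\begin{equation}\label{res}
r=(G''(v_i)-\lambda^2)\sum_{k\ne i}y_k+O\Bigl(\sum_{k\ne i}y_k^2\Bigr),\qquad
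|r|\ls\min\{a,\,a^{1/2}e^{-\lambda|x-c_i|}\}\qquad\text{on }I_i .
\end{equation}
On all of $\R$ we have $|y_k|\ls a^{1/2}e^{\lambda|x-c_i|/2}$, so that
\begin{equation}\label{pot}
|G''(w)-G''(v_i)|\,v_i'\ls a^{1/2}e^{-\lambda|x-c_i|/2}.
\end{equation}
Since $r_x=\sum_is_i(G''(w)-G''(v_i))v_i'$, these bounds give $\norm r_{H^1}^2\ls a$.

Next we compute $\int rv_i'$. The complement of $I_i$, the quadratic terms in \eqref{res}, and the terms with $|k-i|\ge2$ contribute $O(a^{3/2})$. With the same error we may replace $y_{i\pm1}$ by $\mp s_i\kappa e^{\pm\lambda(x-c_{i\pm1})}$ and integrate over $\R$. Because
\[
\int(G''(v)-\lambda^2)v'e^{\pm\lambda x}\dd x=\Bigl[(v''-\lambda v')e^{\lambda x}\Bigr]_{-\infty}^\infty=-2\kappa\lambda^2,
\]
we obtain
\begin{equation}\label{rv}
\int rv_i'\dd x=s_i(a_i-a_{i-1})+O(a^{3/2}).
\end{equation}
In particular $\partial_{c_i}E(w)=-s_i\int rv_i'=O(a)$. Increasing all gaps simultaneously to infinity shows that $E(w)=Ne_*+O(a)$.

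\step{Step 2: Coercivity.} The operator $-\partial_x^2+G''(v)$ has the ground state $v'>0$ with eigenvalue $0$, and its essential spectrum is $[\lambda^2,\infty)$. Hence $\norm g_{H^1}^2\ls\int g_x^2+G''(v)g^2\dd x+g(0)^2$. We localize with a partition of unity $\sum\chi_i^2=1$ such that $\chi_i(c_i)=1$, $|\chi_i'|\ls\epsilon$, and the support of $\chi_i$ has distance $\gtrsim1/\epsilon$ from the other zeros. For small $\epsilon$ and any potential $q=G''(w)+O(\epsilon)$, this yields
\begin{equation}\label{coer}
\norm g_{H^1}^2\ls\int g_x^2+qg^2\dd x+\sum_ig(c_i)^2\qquad\text{for all }g\in H^1 .
\end{equation}
Note that $f(c_i)=-w(c_i)=O(a)$. With two potentials $q,\tilde q$ of this kind,
\[
-f_{xx}+qf=\mu-r,\qquad E(u)-E(w)=\int rf+\tfrac12(f_x^2+\tilde qf^2)\dd x .
\]
Testing the first equation with $f$ gives $\norm f_{H^1}^2\ls\norm\mu_2^2+a$. The second equation then gives \eqref{EE}.

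Now test the first equation with $\phi^2f$, where $\phi=e^{-\sigma|x-x_0|}$ and $\sigma>0$ is a small constant, and apply \eqref{coer} to $\phi f$. This gives $|f(x_0)|\ls\norm{\phi\mu}_2+a$. Set $\beta:=|\mu(0)|+a+(bD)^{1/2}$. Since $|\mu(x)-\mu(0)|\le(|x|D)^{1/2}$, we conclude that
\begin{equation}\label{fpt}
|f(x)|\ls\beta\,(1+|x|/b)^{1/2}.
\end{equation}

\step{Step 3: Force balance.} We have
\[
\mu=r+\bigl(-f_{xx}+G''(v_i)f\bigr)+\bigl(G''(w)-G''(v_i)\bigr)f+O(f^2).
\]
The second term is orthogonal to $v_i'$. Using \eqref{pot}, \eqref{rv}, \eqref{fpt}, and $|f|\le\epsilon$, we find
\begin{equation}\label{force0}
\int\mu v_i'\dd x=s_i(a_i-a_{i-1})+O\bigl(\beta\min\{\epsilon,\beta\}^{1/2}\bigr).
\end{equation}
The left-hand side equals $2\mu(0)+O((bD)^{1/2})$. Multiply by $s_i$ and sum over $i$. The terms $a_i$ cancel, and $\sum_is_i=1$ because $N$ is odd. Hence $|\mu(0)|\ls(bD)^{1/2}+\epsilon^{1/2}\beta$. By \eqref{force0} and $a_0=0$, the same bound holds for $a$. For small $\epsilon$ it follows that $\beta\ls(bD)^{1/2}$, which proves \eqref{aD} and \eqref{force}.
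\end{proof}

Both duality arguments in this paper rest on one identity. Suppose that $\zeta$ decays as $x\to\infty$, that $\zeta_t+\lambda^2\zeta_{xx}=0$ for $x>B$, and that $\zeta_{xx}=0$ at $x=B$. Put $Q:=G'(u)-\lambda^2(u-1)$, so that $|Q|\ls(u-1)^2$. Then integration by parts gives
\begin{equation}\label{dual}
\frac{\mathrm d}{\mathrm dt}\int_B^\infty(u-1)\zeta\dd x=\int_B^\infty Q\zeta_{xx}+u_x\zeta_{xxx}\dd x+(\mu\zeta_x-\mu_x\zeta)\big|_{x=B}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{l:nash}]
Write $B=B(T)$ and $L=(\theta T)^{1/2}\ge B$. Let $P_\tau$ be the Dirichlet heat semigroup on $\{|x|>B\}$. By \eqref{aD}, at time $T$,
\[
a\ls L^2D+L^{-1},\qquad\norm\mu_{L^2(-B,B)}^2+L\mu(\pm B)^2\ls L^2D .
\]
On $(B,\infty)$, subtract $\mu(B)e^{-(x-B)/L}$ from $\mu$ and use $\norm{g-P_{L^2}g}_2\le L\norm{g_x}_2$ for $g\in H_0^1$. This gives $\norm{\mu-P_{L^2}\mu}_2^2\ls L^2D$. By \eqref{EE},
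\[
\E\le C_1\bigl(\theta TD+L^{-1}+\norm{P_{L^2}\mu}_2^2\bigr),
\]
with $C_1>1$ independent of $\theta$. We fix $\theta=1/C_1$.

To estimate the last term, take $\psi\in L^2(B,\infty)$ of unit norm and put $\zeta(t):=P_{L^2+\lambda^2(T-t)}\psi$. Odd reflection shows that
\[
\norm{\partial_x^k\zeta}_2\ls T^{-k/2},\qquad\norm{\partial_x^k\zeta}_\infty\ls T^{-k/2-1/4}\qquad(0\le k\le3).
\]
By \eqref{EE} and \eqref{outer}, $\norm{u-1}_{H^1(B,\infty)}\ls1$ on $[t_0,T]$. At time $T$ we therefore have
\[
\int_B^\infty\mu\zeta\dd x=\int_B^\infty\lambda^2(u-1)\zeta+Q\zeta+u_x\zeta_x\dd x=\lambda^2\int_B^\infty(u-1)\zeta\dd x+O(T^{-1/4}).
\]
By \eqref{dual} and \eqref{aD}, the last integral differs from its value at $t_0$ by
\[
O\Bigl(T^{-1/4}+T^{-3/4}B^{1/2}\int_{t_0}^TD^{1/2}\dd t\Bigr).
\]
Its value at $t_0$ is at most $\Xi(T)$. Taking the supremum over $\psi$ proves \eqref{nash}. Estimate \eqref{Xi} follows by duality from
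$\norm\zeta_{p'}\ls T^{\frac14-\frac1{2p}}$, $\norm{\zeta/(x-B)}_1\ls T^{-1/4}$, and $\norm{\zeta_x}_2\ls T^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:decay}]
We may assume $t_1<\infty$. Let $\Lambda:=1+\sup_{[t_0,t_1]}t^\gamma\E_+$. Then $\int_t^{t_1}D\le\Lambda t^{-\gamma}$. The Cauchy--Schwarz inequality on dyadic intervals gives $\int_{t_0}^tD^{1/2}\ls\Lambda^{1/2}t^{(1-\gamma)/2}$. So \eqref{nash} reads
\[
\frac{\mathrm d}{\mathrm dt}(t\E)=\E-tD\le C(K+\theta_1^{1/2}\Lambda)\,t^{-\gamma}.
\]
Integration gives $\Lambda\ls K+\theta_1^{1/2}\Lambda$, and hence $\Lambda\ls K$ if $\theta_1$ is small. By \eqref{Ddot}, $D(t)\ls\int_{t-1}^tD$ for $t\ge t_0+1$ and $D(t)\ls D(t_0)$ otherwise. Also $\int_t^{t_1}\Dt\le D(t)+C\int_t^{t_1}D$.
\end{proof}

\begin{remark}[Equal phases at infinity]\label{r:even}
For $u_0\in-1+H^1$, and by symmetry for $u_0\in1+H^1$, the first part of Theorem~\ref{t:res} holds with $N\ge0$ even and $w_c=\sum_is_iv(\cdot-c_i)-1$. Indeed, the proofs of Lemma~\ref{l:cpt} and \eqref{EE} do not use the parity. Define $B$ with $\max|c_i|$ in place of $2|Z|$, so that still $B(T)=o(T^{1/2})$. Interpolation between $\norm\mu_{H^{-1}}\ls1$ and $D\ls1$ gives $\norm\mu_2\ls1$ and $\norm\mu_\infty\ls D^{1/4}$. Using this in place of \eqref{aD} in the proof of Lemma~\ref{l:nash}, we get
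\[
\E(T)\ls a+TD+(TD)^{1/2}+\Xi^2+T^{-1/2}+T^{-3/2}\Bigl(\int_{t_0}^TD^{1/4}\dd t\Bigr)^2 .
\]
The right-hand side tends to zero along any sequence $T\to\infty$ on which $TD(T)\to0$.
\end{remark}

\section{Relaxation under logarithmically divergent excess mass}\label{S:count}

In this section we justify \eqref{reduced} and prove Theorem~\ref{t:count}. Since Section~\ref{S:exist} needs the same estimates uniformly over a family of solutions, we work under the following hypothesis.

\begin{assumption}\label{a:K}
On $[t_0,t_1]$ there holds
\[
D\le\delta,\qquad\max\Bigl\{\E,\,D,\,\int_t^{t_1}\Dt\Bigr\}\le Kt^{-1/2},\qquad B\le Kt^{1/4}.
\]
On $\{|x|>B(t_0)\}$ we have $u(t_0)-\sign x=g_1+g_2+g_3'$ with
\[
\norm{g_1}_1+\norm{(\sqrt{t_0}+|x|)g_2}_\infty+\norm{g_3}_2+\norm{g_3}_\infty\le K .
\]
\end{assumption}

By Lemma~\ref{l:static} and dyadic summation, the assumption implies
\begin{equation}\label{apriori}
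a+\norm f_{H^1}^2\ls t^{-1/8},\qquad\int_{t_0}^tD^{1/2}\dd s\ls t^{1/4},\qquad\int_{t_0}^t\norm f_{H^1}^2\dd s\ls t^{1/2}.
\end{equation}
In particular $\ell_j\gtrsim\log t$ for $t\ge T_*$. Here and below, $T_*$ is a sufficiently large time that depends only on $G$, $E_0$, and $K$.

\subsection{Ingredients and proof of Theorem \ref{t:count}}

The two lemmas below concern a single interval $[T,T']\subset[t_0,t_1]$ with $T_*\le T<T'\le2T$. In them we abbreviate
\[
B:=B(T'),\qquad h:=\log T,\qquad\J:=\int_T^{T'}\sum_j|J_j|\dd t .
\]
Thus $h\ls B\le\sqrt T$. The supply of mass is expressed by $S_\pm(R):=R-U(t_0,\pm R)$.

\begin{lemma}[Duality argument]\label{l:supply}
There are functions $m_0,m_N\in C^1([T,T'])$ such that
\begin{equation}\label{m}
\int_T^{T'}|\dot m_0|+|\dot m_N|\dd t\ls1,\qquad|2m_N(t)-S_+(\sqrt t)|+|2m_0(t)+S_-(\sqrt t)|\ls1,
\end{equation}
and such that $\Theta:=|Z_0-m_0|+|Z_N-m_N|+B^{1/2}\norm f_2$ satisfies
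\begin{equation}\label{Theta}
\Theta\ls B^{1/2}T^{-1/16},\qquad\int_T^{T'}\Theta^2\dd t\ls BT^{1/2}.
\end{equation}
\end{lemma}

For $N\ge3$ we introduce the functional
\[
\Phi(Z):=\sum_{\substack{1\le i<j\le N-1\\ j-i\text{ even}}}|\ell_i-\ell_j|+N(Z_1-Z_{N-1}).
\]

\begin{lemma}[Motion of the layers]\label{l:inner}
Let $N\ge3$ and $1\le j\le N-1$. Then
\begin{gather}
\Bigl|Z_j(T')-Z_j(T)-\int_T^{T'}J_j\dd t\Bigr|\ls\frac{\J+B^{1/2}}h,\label{inner1}\\
\J\le2\Phi(Z(T'))-2\Phi(Z(T))+\frac{CB}h .\label{inner2}
\end{gather}
\end{lemma}

Summing over dyadic intervals gives the reduced system.

\begin{proposition}[Reduced dynamics]\label{p:red}
Let $\max\{t_0,T_*\}\le T_0<t\le t_1$, and put
\[
\mathcal R(t):=\max_{1\le j\le N-1}\Bigl|Z_j(t)-Z_j(T_0)-\int_{T_0}^tJ_j\dd s\Bigr|\qquad(\mathcal R:=0\text{ if }N=1).
\]
Then
\begin{gather}
|2Z_N(t)-S_+(\sqrt t)|+|2Z_0(t)+S_-(\sqrt t)|\ls1+B(t)^{1/2}t^{-1/16}\label{red0},\\
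\mathcal R(t)\ls\frac{B(t)}{\log T_0}+B(t)^{1/2}\log\log t .\label{red1}
\end{gather}
If moreover $B(s)\le K'\log s$ on $[T_0,t]$, then, with constants depending also on $K'$,
\begin{equation}\label{red2}
\mathcal R(t)\ls(\log t)^{1/2},\qquad\int_{T_0}^t\sum_j|J_j|\dd s\ls\log t .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:count}]
Take $U$ and $t_0$ as in the proof of Theorem~\ref{t:res}. By \eqref{shift}, $u(t_0)-v\in\X$ and $S_\pm-M_\pm$ is bounded. The definition of $\X$ gives
\begin{equation}\label{Sosc}
|S_\pm(R')-S_\pm(R)|\ls1\qquad\text{for }1\le R\le R'\le2R .
\end{equation}
By \eqref{Xi}, $\Xi^2\ls t^{-1/2}$, so Corollary~\ref{c:decay} applies with $\gamma=\frac12$ and gives the rate for the energy. By \eqref{Zdot}, $B\ls t^{1/4}$. Hence Assumption~\ref{a:K} holds on $[t_0,\infty)$ for some $K$, which we fix.

By \eqref{red0} and \eqref{Sosc}, $|Z_0|+|Z_N|\ls\log t+B^{1/2}$. If $N\ge3$, the positivity of the gaps and the signs $J_1\ge0\ge J_{N-1}$ give
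\begin{equation}\label{order}
\begin{gathered}
Z_0<Z_2<\dots<Z_{N-1}\le Z_{N-1}(T_0)+\mathcal R,\\
Z_1(T_0)-\mathcal R\le Z_1<Z_3<\dots<Z_N .
\end{gathered}
\end{equation}
For every $N$ we thus obtain from \eqref{red1} that
\[
B(t)\ls B(T_0)+\log t+\frac{B(t)}{\log T_0}+B(t)^{1/2}\log\log t ,
\]
with a constant independent of $T_0$. We fix $T_0$ large and conclude that $B(t)\ls\log t$. So $c_i=O(\log t)$. The formula for $\sum_is_ic_i=Z_0+Z_N$ follows from \eqref{red0}.

Now let $N\ge3$. Since $a_{j+1}-a_{j-1}=4\ell_jJ_j$, $a_0=a_N=0$, and $N$ is odd, we have $a\ls\sum_j\ell_j|J_j|$. By \eqref{red2}, $\int_T^{2T}a\dd t\ls(\log T)^2$. Each interval $[T,2T]$ with $T$ large therefore contains a time $t$ at which
\[
\ell_j(t)\ge\lambda^{-1}\log t-C\log\log t\qquad\text{for all }j .
\]
The $(N-1)/2$ gaps with odd index add up to $Z_{N-1}-Z_0$, and those with even index add up to $Z_N-Z_1$. By \eqref{order}, \eqref{red0}, and \eqref{red2}, at this time
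\[
\tfrac12S_\pm(\sqrt t)\ge\frac{N-1}{2\lambda}\log t-C(\log t)^{1/2}.
\]
By \eqref{Sosc}, $M_\pm(R)\ge\frac{2(N-1)}\lambda\log R-C(\log R)^{1/2}$ for all large $R$. This proves \eqref{count}.
\end{proof}

\subsection{Proofs of auxiliary results}

\begin{proof}[Proof of Lemma \ref{l:supply}]
For $x\ge B$ and $\tau\ge0$ let
\[
\chi(\tau,x):=\operatorname{erfc}\frac{x-B}{2\lambda\sqrt{\tau+1}} .
\]
Then $\chi_\tau=\lambda^2\chi_{xx}\ge0$, and at $x=B$ we have $\chi=1$ and $\chi_{xx}=0$. Define
\[
2m_N(t):=B-U(t_0,B)+\int_B^\infty(1-u(t_0))\,\chi(t-t_0)\dd x .
\]

\step{Step 1: Proof of \eqref{m}.} We treat $g_1$, $g_2$, and $g_3'$ separately. Since $\chi$ is monotone in $\tau$, the first two contribute at most
\[
\int_B^\infty(|g_1|+|g_2|)\bigl(\chi(T'-t_0)-\chi(T-t_0)\bigr)\dd x
\]
to the total variation. This is $O(1)$ for $g_1$. For $g_2$ and $T\ge2t_0$, the difference in parentheses is at most $C(x-B)T^{-1/2}e^{-(x-B)^2/(CT)}$, and we use $|g_2|\le K/x$. For $T\le2t_0$ we use $|g_2|\le Kt_0^{-1/2}$ and $\norm{\chi(T'-t_0)}_1\ls t_0^{1/2}$. Finally, $|\int g_3'\chi_\tau|=|\int g_3\chi_{x\tau}|\ls(\tau+1)^{-5/4}$ is integrable in $\tau$.

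For the second estimate, note that
\[
2m_N(t)-S_+(\sqrt t)=\int_B^\infty(1-u(t_0))\bigl(\chi(t-t_0)-\mathbf 1_{x<\sqrt t}\bigr)\dd x .
\]
The function in the last parentheses is bounded, has total variation at most $2$, and vanishes at $B$. This takes care of $g_1$ and $g_3'$. For $g_2$ and $t\ge2t_0$, this function is $O(x/\sqrt t)$ for $x<\sqrt t$ and has a Gaussian tail beyond. For $t\le2t_0$, its $L^1$ norm is $O(t_0^{1/2})$.

\step{Step 2: Proof of \eqref{Theta}.} Apply \eqref{dual} with $\zeta(s)=\chi(t-s)$ and integrate over $s\in[t_0,t]$. The term $\mu_x\zeta$ at $x=B$ integrates to $U(t,B)-U(t_0,B)$. By \eqref{Zdot} and \eqref{outer},
\[
B-U(t,B)=2Z_N(t)+O\bigl(B^{1/2}\norm{f(t)}_2+1/T\bigr).
\]
With $n(s):=\norm{f(s)}_{H^1}+1/T$ and \eqref{aD}, we arrive at
\[
|Z_N-m_N|(t)\ls B^{1/2}n(t)+\int_{t_0}^t\frac{(BD(s))^{1/2}}{(t-s+1)^{1/2}}+\frac{n(s)^2}{t-s+1}+\frac{n(s)}{(t-s+1)^{5/4}}\dd s .
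\]
By \eqref{apriori}, the part $s\le T/2$ of the integral is $O(B^{1/2}T^{-1/4})$, which is consistent with both bounds in \eqref{Theta}. On the remaining range we have
\[
\norm{D^{1/2}}_{L^2_s}\ls T^{-1/4},\qquad\norm n_{L^2_s}\ls T^{1/4},\qquad n\ls T^{-1/16}.
\]
So this part of the integral is pointwise $O(B^{1/2}h^{1/2}T^{-1/4}+hT^{-1/8}+T^{-1/16})$. By Young's convolution inequality, its norm in $L^2(T,T')$ is $O(B^{1/2}T^{1/4}+hT^{3/16}+T^{1/4})$. This proves \eqref{Theta}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:inner}]
\leavevmode

\step{Step 1: An equation for $Z$.} With the conventions $v_0:=1$ and $v_{N+1}:=-1$, the functions
\[
\omega_k:=\tfrac12(v_k-v_{k+1})\ge0,\qquad0\le k\le N,
\]
form a partition of unity adapted to the plateaus. We have $\partial U_Z/\partial Z_k=-2s_k\omega_k$, so that
\[
\mu_x=U_t=-2\sum_{k=0}^Ns_k\omega_k\dot Z_k+F_t .
\]
For $1\le j\le N-1$, multiply by $-\frac12s_j\omega_j$ and integrate. By \eqref{force}, the left-hand side becomes
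\[
\frac{s_j}4\int\mu\,(v_j'-v_{j+1}')\dd x=\ell_jJ_j+O\bigl((BD)^{3/4}\bigr).
\]
Put $\Gamma_{jk}:=s_js_k\int\omega_j\omega_k$ and $P_j:=\frac12s_j\int F\omega_j$. Since $\int\omega_j=\ell_j$ and $\int\omega_j(1-\omega_j)\ls1$, we obtain from \eqref{Zdot}
\[
\Gamma_{jk}=\ell_j\delta_{jk}+O(1),\qquad|\dot\Gamma_{jk}|\ls\Dt^{1/2},\qquad|P_j|\ls\ell_j\Theta,\qquad\Bigl|\int F\,\partial_t\omega_j\dd x\Bigr|\ls\Theta\Dt^{1/2}.
\]
Therefore
\begin{equation}\label{Zeq}
\sum_{k=0}^N\Gamma_{jk}\dot Z_k=\ell_jJ_j+\dot P_j+O\bigl((BD)^{3/4}+\Theta\Dt^{1/2}\bigr).
\end{equation}

\step{Step 2: Removing the rough terms.} Split $Z$ into $Z'=(Z_1,\dots,Z_{N-1})$ and $Z''=(Z_0,Z_N)$, and split $\Gamma$ into the corresponding blocks $\Gamma'$ and $\Gamma''$. Since $\ell_j\gtrsim h$,
\[
(\Gamma')^{-1}=\bigl(I+O(1/h)\bigr)\diag(1/\ell_j).
\]
Let $m=(m_0,m_N)$, and define $\Zt$ by
\[
\Zt'':=m,\qquad\Zt':=Z'-(\Gamma')^{-1}\bigl(P-\Gamma''(Z''-m)\bigr).
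\]
Then $|Z-\Zt|\ls\Theta$. When we differentiate $\Zt'$ and use \eqref{Zeq}, the terms $\dot P$ and $\dot Z''$ cancel. What remains is
\[
\Bigl|\frac{\mathrm d}{\mathrm dt}\Zt_j-J_j\Bigr|\ls\frac1h\Bigl(\sum_k|J_k|+|\dot m|+(BD)^{3/4}+\Theta\Dt^{1/2}\Bigr).
\]
By \eqref{Theta} and Assumption~\ref{a:K},
\[
\int_T^{T'}\Theta\Dt^{1/2}\dd t\ls B^{1/2},\qquad\int_T^{T'}(BD)^{3/4}\dd t\ls B^{3/4}T^{-1/8}\ls B^{1/2}.
\]
Together with \eqref{m}, this gives
\begin{equation}\label{clean}
\int_T^{T'}\Bigl|\frac{\mathrm d}{\mathrm dt}\Zt_j-J_j\Bigr|\dd t\ls\frac{\J+B^{1/2}}h,\qquad\sup_{[T,T']}|Z-\Zt|\ls\frac{B^{1/2}}h .
\end{equation}
In particular \eqref{inner1} holds.

\step{Step 3: Monotonicity.} Let $\tilde\ell_j$ be the gaps associated with $\Zt$ by \eqref{cZ}, and put
\[
\nu_i:=\sum_{k-i\text{ even}}\sign(\tilde\ell_i-\tilde\ell_k).
\]
Within a parity class, $\nu_i$ is an integer that increases strictly with $\tilde\ell_i$. For almost every $t$ we have $\frac{\mathrm d}{\mathrm dt}\Phi(\Zt)=\sum_{j=0}^Np_j\frac{\mathrm d}{\mathrm dt}\Zt_j$ with bounded coefficients $p_j$, where
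\[
p_1=N-\nu_2\ge1,\qquad p_{N-1}=\nu_{N-2}-N\le-1,\qquad p_j=\nu_{j-1}-\nu_{j+1}\quad(2\le j\le N-2).
\]
Hence $p_jJ_j\ge|J_j|$ for $j=1$ and $j=N-1$. For the other $j$, the flux $J_j$ has the sign of $\ell_{j-1}-\ell_{j+1}$, while $p_j$ has the sign of $\tilde\ell_{j-1}-\tilde\ell_{j+1}$. If these signs agree, then again $p_jJ_j\ge|J_j|$. If they do not, then $|\ell_{j-1}-\ell_{j+1}|\ls\Theta$, and so $|J_j|\ls a\Theta/h$.

By \eqref{aD} and \eqref{Theta}, $\int_T^{T'}a\Theta\dd t\ls B$. Integrating and using \eqref{m} and \eqref{clean}, we get
\[
\J\le\Phi(Z(T'))-\Phi(Z(T))+C\Bigl(1+\frac{B+\J}h\Bigr).
\]
For large $T_*$ we can absorb $C\J/h$. Since $B\gtrsim h$, this is \eqref{inner2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:red}]
Estimate \eqref{red0} follows from Lemma~\ref{l:supply} with $T'=t$. For the rest, let $T_n:=\min\{2^nT_0,t\}$ for $0\le n\le\bar n$, where $\bar n$ is the first index with $T_{\bar n}=t$. Let $h_n$, $B_n$, and $\J_n$ be the quantities belonging to $[T_n,T_{n+1}]$. Then $h_n=\log T_0+n\log2$ and $|\Phi(Z(T_n))|+|\Phi(Z(T_{n+1}))|\ls B_n$. Insert \eqref{inner2} into \eqref{inner1} and sum by parts. This gives
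\[
\mathcal R(t)\ls\frac{B(T_0)}{\log T_0}+\frac{B(t)}{\log t}+\sum_{n<\bar n}\Bigl(\frac{B_n}{h_n^2}+\frac{B_n^{1/2}}{h_n}\Bigr).
\]
Now \eqref{red1} follows from $\sum h_n^{-2}\ls1/\log T_0$ and $\sum h_n^{-1}\ls\log\log t$. If $B_n\ls h_n$, the right-hand side is at most $C+C\sum h_n^{-1/2}\ls(\log t)^{1/2}$. In that case, summing \eqref{inner2} also gives $\sum\J_n\ls B(t)+\bar n\ls\log t$.
\end{proof}

\section{Persistence of several kinks}\label{S:exist}

We prove Theorem~\ref{t:exist} by constructing solutions that start at a large time $t_0$. A translation in time then gives the statement.

\subsection{Initial data and trapping}

Fix a reference motion $Z^*(t):=z^*\log t$, where $z^*\in\R^{N+1}$ satisfies
\begin{equation}\label{zstar}
z_N^*=-z_0^*=\frac\alpha4,\qquad z_{j+1}^*-z_{j-1}^*\ge\frac1\lambda\quad(1\le j\le N-1).
\end{equation}
Let $\rho(t):=(\log t)^{3/4}$. Let $\vartheta$ be smooth with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. We take $u(t_0)=U_x(t_0)$, where
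\[
U(t_0,x):=U_z(x)+\int_0^x(g+p)\dd y,\qquad g(x):=-\frac\alpha x\,\vartheta\Bigl(\frac{|x|}{\sqrt{t_0}}\Bigr).
\]
The parameters $z\in\R^{N+1}$ and $p$ are subject to
\[
z_0=Z_0^*(t_0),\quad z_N=Z_N^*(t_0),\quad|z-Z^*(t_0)|\le\rho(t_0),\qquad\norm p_1\le1,\quad\norm p_{H^3}^2\le t_0^{-1/2}.
\]

The gaps of $z$ are at least $\lambda^{-1}\log t_0-2\rho(t_0)$, and $\norm{g+p}_{H^3}^2\ls t_0^{-1/2}$. So for large $t_0$, uniformly in $z$ and $p$, the function $u(t_0)$ has exactly $N$ zeros, and $Z(t_0)=z+o(1)$. Step~1 in the proof of Lemma~\ref{l:static}, applied to the $N$-kink $U_z'$, gives
\begin{equation}\label{init}
|\E(t_0)|+D(t_0)\ls t_0^{-1/2}.
\end{equation}
We may thus take $E_0=Ne_*+1$. For $p=0$ and $t_0$ large, \eqref{data} holds. Moreover,
\begin{equation}\label{Slog}
S_\pm(R)=\alpha\log R+O(1)\qquad\text{for }R\ge\sqrt{t_0}.
\end{equation}

Let $t^\sharp\in(t_0,\infty]$ be the first time at which $D=\delta$ or $|Z-Z^*|=2\rho$. Up to this time we define the $C^1$ curve $Y$ by
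\[
Y_0:=Z_0^*,\qquad Y_N:=Z_N^*,\qquad Y_j(t):=z_j+\int_{t_0}^tJ_j\dd s\quad(1\le j\le N-1).
\]

\begin{lemma}[Trapping]\label{l:trap}
If $t_0$ is large, independently of $z$ and $p$, then $|Z-Y|\ls(\log t)^{1/2}$ up to time $t^\sharp$. If $t^\sharp<\infty$, then $|Y-Z^*|>\rho$ at $t^\sharp$.
\end{lemma}

\begin{proof}
Up to time $t^\sharp$ we have $B\ls\log t$ and $\ell_j\ge\lambda^{-1}\log t-4\rho$. So $a\le t^{-3/4}$, and \eqref{EE} gives $\E\ge-t^{-1/2}$. The decomposition in Assumption~\ref{a:K} holds with $g_1=U_z'-\sign x+p$, $g_2=g$, and $g_3=0$, with a constant independent of $t_0$. By \eqref{Xi}, \eqref{init}, and Corollary~\ref{c:decay}, all of Assumption~\ref{a:K} holds up to $t^\sharp$, with $K$ independent of $t_0$, $z$, and $p$.

For $t_0\ge T_*$ we apply Proposition~\ref{p:red} with $T_0=t_0$. Together with \eqref{Slog}, it gives the first claim. Since $D\le Kt_0^{-1/2}<\delta$, a finite $t^\sharp$ requires $|Z-Z^*|=2\rho$. The second claim follows because $(\log t)^{1/2}=o(\rho)$.
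\end{proof}

\subsection{Proof of Theorem \ref{t:exist}}

By Lemma~\ref{l:trap}, it suffices to find data for which $|Y-Z^*|\le\rho$ up to time $t^\sharp$. Then $t^\sharp=\infty$, the solution has exactly $N$ zeros at all times, and
\[
c_i=(z_{i-1}^*+z_i^*)\log t+O(\rho).
\]

\step{Part (ii).} Take $z^*=(-\frac\alpha4,0,0,\frac\alpha4)$ and $z=Z^*(t_0)$. Up to time $t^\sharp$ we have $|J_j|\ls t^{-\lambda\alpha/4}e^{4\lambda\rho}$. This is integrable because $\lambda\alpha>4$. Hence $|Y-Z^*|\le1$ for large $t_0$ and every admissible $p$.

\step{Part (i).} Take $p=0$. For $0\le i\le\frac{N-1}2$, set
\[
z_{N-2i}^*=-z_{2i}^*:=\frac\alpha4-\frac i\lambda>0,\qquad\sigma_{2i}=\sigma_{N-2i}:=1-2^{-i}.
\]
Equality holds in \eqref{zstar}, and $z_{i-1}^*+z_i^*=(i-\frac{N+1}2)/\lambda$, as required. Let $\xi:=Y-Z^*$, and consider the moving box
\begin{equation}\label{box}
|\xi_j(t)|\le\sigma_j\,\rho(t),\qquad1\le j\le N-1 .
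\end{equation}

We claim that, for large $t_0$, the curve $\xi$ crosses every face of the box strictly outward. By the reflection symmetry it is enough to consider even $j=2i$ with $i\ge1$. By Lemma~\ref{l:trap},
\[
\ell_{j-1}=\frac{\log t}\lambda+\xi_j-\xi_{j-2}+o(\rho),\qquad
t\dot\xi_j=\frac{t\,(a_{j+1}-a_{j-1})}{4\ell_j}+\frac\alpha4-\frac i\lambda .
\]
Note also that $t\dot\rho=o(1)$. All error terms are uniform as $t_0\to\infty$.

Suppose that \eqref{box} holds and $\xi_j=\sigma_j\rho$. Then $\xi_j-\xi_{j-2}\ge2^{-i}\rho$, so that $ta_{j-1}=o(1)$. Hence
\[
t\dot\xi_j\ge\frac\alpha4-\frac{N-1}{2\lambda}-o(1)>\sigma_j\,t\dot\rho .
\]
This is where the assumption $\alpha>2(N-1)/\lambda$ is used.

Suppose that \eqref{box} holds and $\xi_j=-\sigma_j\rho$. Then $\xi_j-\xi_{j-2}\le-2^{-i}\rho$, so that $ta_{j-1}\ge e^{\rho/C}$. If $j<N-1$, we also have $\xi_{j+2}-\xi_j\ge-2^{-i-1}\rho$, so that $a_{j+1}\le\frac12a_{j-1}$. For $j=N-1$ this inequality is trivial. Since $\ell_j\ls\log t$,
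\[
t\dot\xi_j\le-\frac{e^{\rho/C}}{C\log t}+\frac\alpha4<-\sigma_j\,t\dot\rho .
\]
This proves the claim.

Parametrize the initial data by
\[
\eta:=\Bigl(\frac{\xi_j(t_0)}{\sigma_j\rho(t_0)}\Bigr)_{1\le j\le N-1}\in[-1,1]^{N-1}.
\]
Assume that for every $\eta$ the curve $\xi$ reaches the boundary of the box at a finite first time $\tau(\eta)<t^\sharp$. By continuous dependence on the data and the strict crossing, $\tau$ is continuous. Also $\tau=t_0$ on the boundary of the cube. Then
\[
\eta\mapsto\Bigl(\frac{\xi_j(\tau)}{\sigma_j\rho(\tau)}\Bigr)_{1\le j\le N-1}
\]
is a continuous retraction of the cube onto its boundary, which contradicts Brouwer's theorem. Hence \eqref{box} holds up to time $t^\sharp$ for some $\eta$, and the proof is complete. \qed

\end{document}
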